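\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniform estimates on defects in homogenization]{Uniform estimates on the defects of manifold valued minimizers in homogenization}
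\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Energy minimizing maps into a compact manifold are studied in an $N$-dimensional medium oscillating at scale $\e$. We prove that the gradient is bounded in weak $L^3$ and that the singular set has bounded $(N-3)$-dimensional measure, locally and uniformly in $\e$. In dimension three the number of defects thus stays bounded. The exponents are optimal, and are those of Naber \& Valtorta for a homogeneous medium. The estimates hold at all scales for periodic H\"older coefficients, and above the scale $\e$ in every measurable medium which homogenizes at an algebraic rate. The proof combines an approximate monotonicity formula with an entropy inequality, which replaces the Reifenberg theorem and the covering arguments of the homogeneous theory.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Homogenization replaces a material with a fine microstructure by an effective one. For integral functionals the effective energy is identified by $\Gamma$-convergence, and minimizers converge weakly as the size $\e$ of the microstructure tends to zero. A finer question is whether the minimizers at scale $\e$ are as regular as those of the effective problem, with bounds independent of $\e$. For linear periodic systems it was answered by Avellaneda \& Lin \cite{AL}. Estimates of their type are now the basis of the quantitative theory, in random media as well \cite{AS,AKM,GNO}. More recently Lin \& Shen \cite{LS} obtained uniform bounds on the critical sets of solutions.

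In liquid crystals and ferromagnets the unknown takes its values in a manifold. The $\Gamma$-limit under this constraint was computed by Babadjian \& Millot \cite{BM}, building on \cite{DFMT}; see \cite{AD} for ferromagnetic composites. The main feature of such materials is that minimizers have defects, and these are invisible to $\Gamma$-convergence. For the Dirichlet energy in dimension $N$ they are well understood. The singular set has dimension at most $N-3$ by Schoen \& Uhlenbeck \cite{SU}, and the number of defects of $\Sb^2$-valued minimizers was bounded in \cite{ALi} for $N=3$. The gradient is locally in $L^q$ for $q<3$ by Cheeger \& Naber \cite{CN}. The sharp result is due to Naber \& Valtorta \cite{NV}: locally, the gradient is in weak $L^3$ and the singular set has finite $\HH^{N-3}$ measure.

With smooth periodic coefficients these theorems apply for each $\e$, but their constants degenerate as $\e\to0$. They rest on the monotonicity formula, whose error on a ball of radius $r$ is of order $r/\e$. The results we know which are insensitive to $\e$ are those for bounded measurable coefficients \cite{Shi,IW}, where the singular set is shown to be $\HH^{N-2}$-negligible. Convergence to the homogenized minimizer does not settle the matter either, since many defects could collapse to a single one in the limit.
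\vskip5pt

We show here that the sharp estimates hold uniformly in $\e$. Let $N\ge3$, and let $\M$ be a compact connected smooth submanifold of $\Rb^d$ without boundary. Fix $\lambda\in(0,1]$, and denote by $\Sb_\lambda$ the set of symmetric $N\times N$ matrices $b$ with $\lambda I\le b\le I$. For $\xi\in\Rb^{d\times N}$ with columns $\xi_i$ we put $b[\xi]:=\sum_{i,j}b_{ij}\,\xi_i\cdot\xi_j$. The coefficient $a$ always satisfies
\begin{itemize}
\item[$(H_1)$] $a$ is measurable with values in $\Sb_\lambda$.
\end{itemize}
A map $u\in H^1(B;\M)$ is \emph{$a$-minimizing} in a ball $B$ if it minimizes $\int_B a[\nabla u]\,dz$ among $\M$-valued maps with the same trace. Its singular set $\sing u$ consists of the points in no neighborhood of which $u$ is continuous. For periodic $a$ this is the problem of \cite{BM} with $f(y,\xi)=a(y)[\xi]$. The tangentially homogenized density is then $a_{\rm hom}[\xi]$, where $a_{\rm hom}$ is the usual homogenized matrix. In the first theorem we assume that
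\begin{itemize}
\item[$(H_2)$] $a$ is $1$-periodic, and $|a(y)-a(y')|\le L|y-y'|^\gamma$ for some $L\geq1$ and $\gamma\in(0,1]$.
\end{itemize}

\begin{theorem}\label{thm1}
Assume $(H_1)$ and $(H_2)$. Let $\e\in(0,1]$, and let $u_\e$ be $a(\cdot/\e)$-minimizing in $B_2$ with $\int_{B_2}|\nabla u_\e|^2\le\Lambda$. There is $C=C(N,\M,\lambda,L,\gamma,\Lambda)$, independent of $\e$, such that for every $r\in(0,1]$,
$$\LL^N\big(\{x\in B_1:\ |\nabla u_\e(x)|>1/r\}\big)\le Cr^3\,,$$
and $B_1\cap\sing u_\e$ can be covered by $Cr^{3-N}$ balls of radius $r$. In particular
$$\HH^{N-3}(B_1\cap \sing u_\e)\le C\,,$$
and for $N=3$ the map $u_\e$ has at most $C$ singular points in $B_1$.
\end{theorem}

Above the scale $\e$, neither periodicity nor continuity is needed. We say that $a$ is \emph{$h$-close} to $b\in\Sb_\lambda$ on a ball $B$ of radius $r$ if there are $\psi_1,\dots,\psi_N\in H^1(B)$ with $\dive(a\nabla\psi_i)=0$ and
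$$\|\psi_i-z_i\|_{L^2(B)}+\|a\nabla\psi_i-be_i\|_{H^{-1}(B)}\le h\,r^{1+N/2}\,.$$
Here $z_i$ is the $i$-th coordinate function and $\{e_i\}$ is the canonical basis. We replace $(H_2)$ by
\begin{itemize}
\item[$(H_3)$] there are $\bar a\in\Sb_\lambda$, $\e\in(0,1/4]$, $L\ge1$ and $\gamma\in(0,1]$ such that $a$ is $L(\e/r)^\gamma$-close to $\bar a$ on every ball $B_r(x)\subset B_2$ with $r\ge\e$.
\end{itemize}
The gradient is now measured by $G_\e u(x):=\sup_{\e\le t\le1/4}\big(\fint_{B_t(x)}|\nabla u|^2\big)^{1/2}$.

\begin{theorem}\label{thm2}
Assume $(H_1)$ and $(H_3)$, and let $u$ be $a$-minimizing in $B_2$ with $\int_{B_2}|\nabla u|^2\le\Lambda$. There is $C=C(N,\M,\lambda,L,\gamma,\Lambda)$ such that
$$\LL^N\big(\{x\in B_1:\ G_\e u(x)>1/r\}\big)\le Cr^3\quad\text{for every }r>0\,,$$
and $B_1\cap\sing u$ can be covered by $Cr^{3-N}$ balls of radius $r$ for every $r\in[\e,1]$.
\end{theorem}

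Hypothesis $(H_3)$ holds for $a(\cdot/\e)$ whenever $a$ is periodic (Lemma \ref{examples}). For stationary random coefficients with a finite range of dependence, the error estimates of \cite[Chapter 2]{AKM} and a union bound give it with probability at least $1-\e$, with microscale $C\e|\log\e|^C$ in place of $\e$. The exponents in both theorems are optimal already for $a=I$ and $\M=\Sb^2$. This is shown by the minimizer $z'/|z'|$, where $z'=(z_1,z_2,z_3)$ (see \cite{BCL}). Theorem \ref{thm1} also turns the weak convergence of minimizers into strong two-scale convergence in $L^q$ for all $q<3$ (Corollary \ref{strong}).
\vskip5pt

The proof has two new ingredients. The first one is a monotonicity inequality with an error $(\e/r)^\alpha$, which is summable over the dyadic scales $r\geq\e$. It is obtained by removing the oscillations of $u$ away from its defects, deforming the resulting map, and restoring the oscillations. The second one is a way to count defects. We spread them by the heat flow and compute the entropy of the resulting density. Its growth over the scales is controlled by the radial derivatives in the monotonicity inequality. The idea of bounding a covariance matrix by radial derivatives comes from \cite{NV}, and the entropy identities are classical in information theory \cite{V,GSV}. We are not aware that they have been combined before. For constant coefficients this gives a short proof of the volume estimate of \cite{NV}, though not of the rectifiability proved there.

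Our estimates are interior ones, and they concern energies which are isotropic in the target. For general quadratic integrands, such as the laminate in \cite[Section 2]{BM}, the limit problem itself lacks a monotonicity formula (see \cite{CL}), and we make no claim about them.
\vskip5pt

Section 2 compares the oscillating energy with the effective one. Section 3 deals with small energies, and Section 4 with the counting argument. The monotonicity inequality is proved in Section 5, which ends with the proofs of the two theorems.

\subsection*{Notations}

\noindent Balls $B_r(x)$ are open, $B_r:=B_r(0)$, and repeated indices are summed. The space $H^{-1}(B)$ is the dual of $H^1_0(B)$ normed by $\|\nabla\varphi\|_{L^2}$. It is a Hilbert space, and its norm decreases under restriction to a smaller ball. Hence if $a$ is $h$-close to $b$ on $B_r(x)$, it is $(r/s)^{1+N/2}h$-close to $b$ on any $B_s(y)\subset B_r(x)$. Given a map $u$, we write $\bar u_{x,r}$ for its mean over $B_r(x)$, and
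$$E(x,r):=r^{2-N}\int_{B_r(x)}|\nabla u|^2\,dz\,,\qquad \RR(x,r):=r^{-N-2}\big\|(z-x)\cdot\nabla u\big\|^2_{H^{-1}(B_r(x))}\,.$$
These quantities and the notion of closeness are invariant under translations and dilations. Moreover $\RR\le CE$.

We set $v^s:=\omega_s*v$, where $\omega_s\geq0$ is a standard even mollifier with support in $B_s$. The nearest point projection $\Pi$ onto $\M$ is smooth near $\M$, where it satisfies
\begin{equation}\label{proj}
b[D\Pi(y)\xi]\le\big(1+C\dist(y,\M)\big)\,b[\xi]\,.
\end{equation}
Constants $C$ and $c$ depend only on $N,\M,\lambda$, and on those of $\Lambda,L,\gamma$ which occur in the statement at hand. The linear estimates of De Giorgi, Nash and Stampacchia are used as in \cite[Chapter 8]{GT}.

\section{Properties of the oscillating energy}

\noindent This section gives quantitative forms of the two inequalities of $\Gamma$-convergence, and derives from them a compactness property of minimizers. We first check closeness in two basic situations.

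\begin{lemma}\label{examples}
\begin{itemize}
\item[(i)] If $a$ is $1$-periodic, then $a(\cdot/\e)$ is $C\e/r$-close to $a_{\rm hom}$ on every ball of radius $r\ge\e$.
\item[(ii)] If $|a-b|\le h$ on a ball, then $a$ is $Ch$-close to $b$ on this ball.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $\chi_i^\#$ be the periodic corrector with zero mean, and take $\psi_i=z_i+\e\chi^\#_i(z/\e)$. The field $a(e_i+\nabla\chi_i^\#)-a_{\rm hom}e_i$ is periodic with zero mean. Each of its components is therefore the divergence of a periodic $L^2$ field, which gives the $H^{-1}$ bound. For (ii), solve the Dirichlet problem with datum $z_i$. The energy estimate gives $\fint|\nabla\psi_i-e_i|^2\le Ch^2$, and Poincar\'e's inequality concludes.
\end{proof}

\begin{lemma}\label{comp}
Let $a$ be $h$-close to $b$ on $B_4$ with $h\le1$, and set $\chi_i:=\psi_i-z_i$. There is $\kappa=\kappa(N,\lambda)\in(0,1/2]$ for which the following properties hold.
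\begin{itemize}
\item[(i)] We have $\|\chi_i\|_{L^\infty(B_3)}\le Ch^\kappa$. For $g\in C^2_c(B_3)$ and $v\in H^1(B_3)$,
\begin{align}
\Big|\int g\,\nabla v\cdot(a\nabla\psi_i-be_i)\Big|&\le Ch\|g\|_{C^2}\|\nabla v\|_{L^2(B_3)}\,,\label{dc1}\\
\Big|\int g\,(a\nabla\psi_i\cdot\nabla\psi_j-b_{ij})\Big|&\le Ch\|g\|_{C^2}\,.\label{dc2}
\end{align}
\item[(ii)] If $v\in H^1(B_3;\Rb^d)$, $s\le1$ and $B_s(y)\subset B_3$, then
$$b[\nabla v^s(y)]\le\big(\omega_s*a[\nabla v]\big)(y)+Chs^{-2N-2}\|\nabla v\|^2_{L^2(B_3)}\,.$$
\item[(iii)] Let $B\subset B_3$ be a ball, $w\in H^1(B;\M)$ and $P\in C^2_c(B;\Rb^{d\times N})$. If $q:=h^\kappa\|P\|_{C^2}\le c$, then $\tilde w:=\Pi(w+\chi_iP_i)$ belongs to $H^1(B;\M)$, has the same trace as $w$, and
$$\Big(\int_Ba[\nabla\tilde w]\Big)^{1/2}\le(1+Cq)\Big\{\Big(\int_Bb[\nabla w]\Big)^{1/2}+2\|\nabla w-P\|_{L^2(B)}+Cq\Big\}\,.$$
\end{itemize}
\end{lemma}

\begin{proof}
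By the estimates of Caccioppoli and De Giorgi--Nash, $\psi_i$ is bounded in $H^1(B_3)$ and in a H\"older space on $B_3$. Interpolating with $\|\chi_i\|_{L^2}\le Ch$ gives the $L^\infty$ bound. The field $F=a\nabla\psi_i-be_i$ is divergence free. Thus $\int g\nabla v\cdot F=-\int(v-\bar v_{0,3})\nabla g\cdot F$, and \eqref{dc1} follows. Taking $v=\psi_j$ and using $\int g\,be_i\cdot\nabla\chi_j=-\int\chi_j\,be_i\cdot\nabla g$, we get \eqref{dc2}.

To prove (ii), let $g=\omega_s(y-\cdot)$ and $\xi=\nabla v^s(y)=\int g\nabla v$. Expanding $0\le\int g\,a[\nabla v-\xi_i\otimes\nabla\psi_i]$ by means of (i) yields
$$b[\xi]\le\int g\,a[\nabla v]+Ch\|g\|_{C^2}\big(|\xi|\,\|\nabla v\|_{L^2}+|\xi|^2\big)\,.$$
It remains to note that $\|g\|_{C^2}\le Cs^{-N-2}$ and $|\xi|\le Cs^{-N/2}\|\nabla v\|_{L^2}$.

In (iii) we have $|\chi_iP_i|\le Cq$ and
$$\nabla(w+\chi_iP_i)=P_i\otimes\nabla\psi_i+(\nabla w-P)+\chi_i\nabla P_i\,.$$
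By \eqref{dc2}, $\int a[P_i\otimes\nabla\psi_i]\le\int b[P]+Cq^2$. We conclude by the triangle inequality and \eqref{proj}.
\end{proof}

To glue maps we use Luckhaus' lemma \cite{Lu}, in the form given in \cite[Section 2.6]{Si} followed by the projection $\Pi$.

\begin{lemma}\label{luck}
Let $v_0,v_1\in H^1(\partial B_1;\M)$ and $\sigma\in(0,1/2)$. Put $A=\int_{\partial B_1}(|\nabla v_0|^2+|\nabla v_1|^2)$ and $A'=\int_{\partial B_1}|v_0-v_1|^2$. If $\sqrt{AA'}+A'\le c\,\sigma^N$, there is a map in $H^1(B_1\setminus \overline B_{1-\sigma};\M)$ with traces $v_0$ and $v_1(\cdot/(1-\sigma))$, whose Dirichlet energy is at most $C(\sigma A+A'/\sigma)$.
\end{lemma}

\begin{proposition}\label{compact}
Let $u_n$ be $a_n$-minimizing in $B_4$ with bounded energies. Assume that $a_n$ is $h_n$-close to $b_n$ on $B_4$, where $h_n\to0$ and $b_n\to b$. Then a subsequence converges weakly in $H^1(B_4)$ and strongly in $L^2(B_4)$ to a map $v$ which is $b$-minimizing in $B_2$. Moreover $a_n[\nabla u_n]\,dz\overset{*}{\rightharpoonup}b[\nabla v]\,dz$ as measures in $B_2$.
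\end{proposition}

\begin{proof}
We may assume that $u_n\to v$ as stated, and that the measures converge to some $\nu$. Lemma \ref{comp}(ii) gives $b[\nabla v^s]\le\omega_s*\nu$. Letting $s\to0$, we get $b[\nabla v]\,dz\le\nu$ in $B_3$.

By Fatou's lemma there is $R\in(2,3)$ such that, along a subsequence, the traces of $u_n$ on $\partial B_R$ are bounded in $H^1$ and converge in $L^2$ to the trace of $v$. Let $v'\in H^1(B_R;\M)$ coincide with $v$ outside $B_2$. For small $\sigma$, apply Lemma \ref{comp}(iii) to $w=v'(\cdot/(1-\sigma))$ in $B_{(1-\sigma)R}$, and join the resulting map to $u_n$ on $\partial B_R$ by Lemma \ref{luck}. This is a competitor for $u_n$. Let $n\to\infty$, then $P\to\nabla w$ in $L^2$, and finally $\sigma\to0$. We obtain $\nu(B_R)\le\int_{B_R}b[\nabla v']$. The choice $v'=v$ shows that $\nu=b[\nabla v]\,dz$ in $B_R$, and a general $v'$ then gives the minimality of $v$.
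\end{proof}

\section{The small energy estimates}

\noindent We now show that a minimizer with small energy is H\"older continuous in any medium, and Lipschitz continuous down to the microscale in a medium which homogenizes. The variations $\Pi(u+t\varphi)$ show that an $a$-minimizing map satisfies
\begin{equation}\label{EL}
\Big|\int a_{ij}\,\partial_iu\cdot\partial_j\varphi\Big|\le C\int|\nabla u|^2|\varphi|\qquad\text{for all }\varphi\in H^1_0\cap L^\infty\,.
\end{equation}
The first lemma is essentially known (see \cite{HKL,Lu,Shi,IW}). We include a proof in the form we need.

\begin{lemma}\label{holder}
There are $\delta_0>0$ and $\beta\in(0,1/4]$, depending only on $N,\M,\lambda$, with the following property. If $u$ is $a$-minimizing in $B_r(x)$ and $E(x,r)\le\delta_0$, then for $0<s\le r$,
\begin{gather}
E(x,s/2)\le\tfrac1{16}E(x,s)+C\fint_{B_s(x)}|u-\bar u_{x,s}|^2\,,\label{hybrid}\\
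E(x,s)\le C(s/r)^{2\beta}\,,\qquad \osc_{B_{s/4}(x)}u\le C(s/r)^\beta\,.\label{decay}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1.} We show that \eqref{hybrid} holds whenever $E(x,s)\le\delta_1$, for some $\delta_1>0$. Take $B_s(x)=B_1$, and put $e=E(0,1)$ and $A'=\int_{B_1}|u-\bar u_{0,1}|^2\le Ce$. A point $y_0\in\M$ closest to $\bar u_{0,1}$ satisfies $\int_{B_1}|u-y_0|^2\le4A'$. Choose $R\in(1/2,1)$ with $\int_{\partial B_R}|\nabla u|^2\le Ce$ and $\int_{\partial B_R}|u-y_0|^2\le CA'$. Join $u|_{\partial B_R}$ to the constant $y_0$ by Lemma \ref{luck}, which is possible if $e\le c\sigma^N$. Minimality gives $E(0,1/2)\le C\sigma e+CA'/\sigma$, and we fix $\sigma$ small.
\vskip5pt

{\bf Step 2.} Keep this normalization, and let $v$ solve $\dive(a\nabla v)=0$ with $v=u$ on $\partial B_1$. For bounded $g$, the solution $\varphi\in H^1_0(B_1)$ of $\dive(a\nabla\varphi)=g$ satisfies $\|\varphi\|_\infty\le C\|g\|_\infty$. Using it in \eqref{EL}, we get $\|u-v\|_{L^1}\le Ce$ by duality. Since $\|u-v\|_{L^{2N/(N-2)}}\le Ce^{1/2}$, interpolation yields $\|u-v\|^2_{L^2}\le Ce^{1+2/(N+2)}$. The De Giorgi--Nash estimate for $v$, with exponent $\beta_0\in(0,1)$, then gives
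$$\fint_{B_t}|u-\bar u_{0,t}|^2\le C\big(t^{2\beta_0}+t^{-N}e^{2/(N+2)}\big)e\qquad\text{for }t\le1\,.$$
If $2^{J(N-2)}e\le\delta_1$, we may use Step 1 at the radii $2^{-j}$ for $0\le j<J$. This leads to
$$E(0,2^{-J})\le C\big(2^{-2\beta_0J}+2^{JN}e^{2/(N+2)}\big)e\,.$$
Fix $J$ large and then $\delta_2$ small, so that the right hand side is at most $e/2$ when $e\le\delta_2$.

If $\delta_0\le2^{2-N}\delta_2$, we can iterate this decay at every $y\in B_{r/2}(x)$. We obtain $E(y,t)\le C(t/r)^{2\beta}\delta_0$ for $t\le r/2$. Morrey's lemma gives \eqref{decay}, and Step 1 gives \eqref{hybrid} if $\delta_0$ is small enough.
\end{proof}

The next proof adapts the iteration of \cite{AL,AS}.

\begin{proposition}\label{lip}
Let $0\le\e\le r$, and let $u$ be $a$-minimizing in $B_r(x)$ with $E(x,r)\le\delta_0$. Assume that $a$ is $L\big((\e/s)^\gamma+(s/r)^\gamma\big)$-close to a fixed $b\in\Sb_\lambda$ on $B_s(x)$ for all positive $s\in[\e,r]$. Then for all such $s$,
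$$\fint_{B_s(x)}|\nabla u|^2\le C\fint_{B_r(x)}|\nabla u|^2\,.$$
\end{proposition}

\begin{proof}
{\bf Step 1.} Rescale $B_s(x)$ to $B_4$. Let $e=\int_{B_4}|\nabla u|^2$, let $h$ be the closeness parameter, and put $\tau=(h+e^{1/2})^{1/(N+4)}$. We claim that some solution $v$ of $\dive(b\nabla v)=0$ in $B_2$ satisfies
\begin{equation}\label{harm}
\|u-v\|_{L^2(B_2)}\le C\tau e^{1/2}\,.
\end{equation}
If $\tau\ge1/2$, a constant will do. Otherwise, for $\varphi\in C_c^\infty(B_3;\Rb^d)$ we test \eqref{EL} with $\varphi+\chi_i\partial_i\varphi$. The gradient of this function is $\partial_i\varphi\otimes\nabla\psi_i+\chi_i\nabla\partial_i\varphi$, so Lemma \ref{comp}(i) gives
$$\Big|\int b_{ij}\,\partial_iu\cdot\partial_j\varphi\Big|\le C(he^{1/2}+e)\|\varphi\|_{C^3}\,.$$
Hence $|\dive(b\nabla u^\tau)|\le C\tau e^{1/2}$ in $B_2$. Also $\|u-u^\tau\|_{L^2(B_2)}\le C\tau e^{1/2}$. The solution $v$ with boundary values $u^\tau$ therefore satisfies \eqref{harm}.
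\vskip5pt

{\bf Step 2.} Back in the original variables, set
$$g(s):=\Big(\fint_{B_s(x)}|\nabla u|^2\Big)^{1/2},\qquad D(s):=\min_{\ell\text{ affine}}\frac1s\Big(\fint_{B_s(x)}|u-\ell|^2\Big)^{1/2},$$
and let $p(s)$ be the gradient of the optimal $\ell$. By \eqref{harm} and the interior $C^2$ estimate for $v-\ell$,
$$D(\theta s)\le C\theta D(s)+C\theta^{-1-N/2}\tau(s)g(s)\qquad\text{for }\theta\le1/4\,.$$
Fix a power $\theta$ of $1/2$ with $C\theta\le1/2$, and let an index $j$ denote evaluation at $s_j=\theta^jr$. As long as $s_j\ge\e$ we have
$$D_{j+1}\le\tfrac12D_j+C\tau_jg_j\,,\qquad|p_{j+1}-p_j|\le CD_j\,,\qquad g_{j+1}\le\tfrac12g_j+C(D_j+|p_j|)\,.$$
The last inequality follows from \eqref{hybrid}, applied at the dyadic radii between $s_{j+1}$ and $s_j$.

Let $A_j=g_0+\sum_{i<j}\tau_ig_i$. The first two inequalities give $\sum_{i\le j}D_i+|p_j|\le CA_j$, and the third one then gives $g_j\le CA_j$. Thus $A_{j+1}\le(1+C\tau_j)A_j$. By \eqref{decay} and the assumption on $a$, we have $\sum_{s_j\ge\e}\tau_j\le C$. Hence $g_j\le Cg_0$, which proves the estimate.
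\end{proof}

Near a defect, a minimizer cannot be almost invariant in $N-2$ directions. Since $\nabla u$ oscillates, we measure this in a weak norm.

\begin{lemma}\label{nondeg}
Given $\Lambda$, there are $\eta,h_0,\theta_0\in(0,1)$ with the following property. Let $u$ be $a$-minimizing in $B_{4r}(x)$ with $E(x,4r)\le\Lambda$, and let $a$ be $h_0$-close to some $b\in\Sb_\lambda$ on this ball. If $E(x,s)>\delta_0$ for some $s\le\theta_0r$, then
$$\sum_{i=1}^{N-2}\|\partial_{\nu_i}u\|^2_{H^{-1}(B_r(x))}\ge\eta\,r^N\quad\text{for all orthonormal vectors }\nu_1,\dots,\nu_{N-2}\,.$$
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$, and suppose that $u_n$ are counterexamples with $\eta=h_0=\theta_0=1/n$. By Proposition \ref{compact}, a subsequence converges to a $b$-minimizing map $v$ which is invariant in $B_1$ along an $(N-2)$-dimensional subspace. Up to a linear change of variables, $v$ is a minimizing harmonic map. By \cite{SU} it is smooth off a closed set of dimension at most $N-3$. By invariance, this set does not meet $B_1$. The convergence of the energies now provides $t>0$ such that $E(0,t)\le\delta_0$ for $u_n$, when $n$ is large. Then \eqref{decay} gives $E(0,s)\le\delta_0$ for all $s\le1/n$ and $n$ large, a contradiction.
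\end{proof}

\section{The counting bound}

\noindent The following proposition involves no equation. It bounds the number of points about which a map is nearly homogeneous, on average over the scales, without being nearly invariant in $k+1$ directions.

\begin{proposition}\label{count}
Let $k\in\{0,\dots,N-1\}$, $0<r_0\le r_1$, $\eta>0$ and $u\in H^1(B_{7r_1};\Rb^d)$. Let $S\subset B_{r_1}$ be a set of $n\geq1$ points at mutual distances at least $r_0$. Assume that for every $x\in S$,
\begin{itemize}
\item[(i)] $\sum_{i=1}^{k+1}\|\partial_{\nu_i}u\|^2_{H^{-1}(B_r(x))}\ge\eta\,r^N$ for all $r\in[r_0,r_1]$ and all orthonormal $\nu_1,\dots,\nu_{k+1}$;
\item[(ii)] $\int_{r_0}^{6r_1}\RR(x,s)\,\frac{ds}s\le H$.
\end{itemize}
Then $n\le Ce^{CH/\eta}(r_1/r_0)^k$, where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\Gamma_t(y)=(2\pi t)^{-N/2}e^{-|y|^2/2t}$, and define
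$$p_t(y):=\frac1n\sum_{x\in S}\Gamma_t(y-x)\,,\qquad\pi_{t,y}(x):=\frac{\Gamma_t(y-x)}{n\,p_t(y)}\,.$$
Then $\pi_{t,y}$ is a probability measure on $S$. Let $t\,\Sigma_t(y)$ be its covariance matrix, and let $\sigma_1\ge\dots\ge\sigma_N\ge0$ be the eigenvalues of $\Sigma_t(y)$. Direct differentiation gives
\begin{equation}\label{hess}
t\,\nabla^2\log p_t=\Sigma_t-I\,.
\end{equation}
Since $\partial_tp_t=\frac12\Delta p_t$, the Fisher information $\mathcal I(t):=\int p_t|\nabla\log p_t|^2=-\int p_t\,\Delta\log p_t$ satisfies the classical identities (see \cite{V})
$$\frac d{dt}\Big(-\int p_t\log p_t\Big)=\frac12\,\mathcal I(t)\,,\qquad\mathcal I'(t)=-\int p_t\,|\nabla^2\log p_t|^2\,.$$
The integrations by parts are legitimate because $p_t$ is a finite sum of Gaussians. Put
$$m(t):=\int p_t\tr\Sigma_t\,dy\,,\qquad\mathcal S(t):=-\int p_t\log p_t\,dy-\frac N2\log t\,.$$
By \eqref{hess}, $t\,\mathcal I=N-m$. In particular $0\le m\le N$, and the two identities become
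\begin{equation}\label{ident}
t\,\mathcal S'(t)=-\frac12\,m(t)\,,\qquad t\,m'(t)=\int p_t\tr(\Sigma_t^2-\Sigma_t)\,dy\,.
\end{equation}

We use $\sigma_i\le1+(\sigma_i^2-\sigma_i)$ for $i\le k$, and $\sigma_i\le2\sigma_{k+1}+(\sigma_i^2-\sigma_i)$ for $i>k$. Summing over $i$ and integrating against $p_t$, we obtain
$$m(t)\le k+t\,m'(t)+2N\int p_t\,\sigma_{k+1}\,dy\,.$$
Now integrate with respect to $dt/(2t)$, and write $t=r^2$. By \eqref{ident},
$$\mathcal S(r_0^2)-\mathcal S(r_1^2)\le k\log\frac{r_1}{r_0}+\frac N2+2N\int_{r_0}^{r_1}\!\!\int p_{r^2}\,\sigma_{k+1}\,dy\,\frac{dr}r\,.$$
The separation of $S$ gives $p_{r_0^2}\le C/(nr_0^N)$, whence $\mathcal S(r_0^2)\ge\log n-C$. The second moment of $p_{r_1^2}$ is at most $(N+1)r_1^2$. Since Gaussians maximize the entropy for a given second moment, $\mathcal S(r_1^2)\le C$. It remains to prove that
\begin{equation}\label{goal}
\eta\int_{r_0}^{r_1}\!\!\int p_{r^2}\,\sigma_{k+1}\,dy\,\frac{dr}r\le CH\,.
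\end{equation}
\vskip5pt

{\bf Step 2.} Fix $r\in[r_0,r_1]$ and $y\in\Rb^N$, and let $y'$ be a point of $S$ closest to $y$. The map $x\mapsto A(x):=(z-x)\cdot\nabla u$ is affine from $\Rb^N$ into the Hilbert space $H^{-1}(B_r(y'))$, with linear part $\nu\mapsto-\partial_\nu u$. Let $\nu_1,\dots,\nu_N$ be orthonormal eigenvectors of $\Sigma_{r^2}(y)$ associated with $\sigma_1,\dots,\sigma_N$. The second moment of $A$ dominates its variance, so (i) gives
\begin{equation}\label{var}
\sum_{x\in S}\pi_{r^2,y}(x)\|A(x)\|^2\ge r^2\sum_{i=1}^N\sigma_i\|\partial_{\nu_i}u\|^2\ge\eta\,r^{N+2}\sigma_{k+1}\,.
\end{equation}

For $x\in S$ put $s_*=r+|x-y'|$. Then $s_*\le3r_1$, and $s_*\le r+2|x-y|$ by the choice of $y'$. If $s_*\le s\le2s_*$, then $B_r(y')\subset B_s(x)$, and therefore $\|A(x)\|^2\le s^{N+2}\RR(x,s)$. Extend $\RR(x,s)$ by zero for $s>6r_1$. Averaging over $s$, we get
$$r^{-N-2}\|A(x)\|^2\le\frac1{\log2}\int_r^{2r+4|x-y|}\Big(\frac sr\Big)^{N+2}\RR(x,s)\,\frac{ds}s\,.$$
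Insert this in \eqref{var}, multiply by $p_{r^2}(y)$, and integrate in $y$. The substitution $y=x+r\zeta$ yields
$$\eta\int p_{r^2}\,\sigma_{k+1}\,dy\le\frac Cn\sum_{x\in S}\int\Gamma_1(\zeta)\int_r^{(2+4|\zeta|)r}\Big(\frac sr\Big)^{N+2}\RR(x,s)\,\frac{ds}s\,d\zeta\,.$$
We integrate with respect to $dr/r$, and exchange the integrations in $r$ and $s$. By (ii), the left hand side of \eqref{goal} is at most $CH\int\Gamma_1(\zeta)(2+4|\zeta|)^{N+2}d\zeta$. This proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{cover}
Given $\Lambda$, let $h_0$ be as in Lemma \ref{nondeg}. Let $0<s\le r_1$, let $u$ be $a$-minimizing in $B_{7r_1}(x_0)$, and let $Z\subset B_{r_1}(x_0)$. Assume that every $x\in Z$ satisfies
$$E(x,s)>\delta_0\qquad\text{and}\qquad\int_s^{6r_1}\RR(x,r)\,\frac{dr}r\le H\,.$$
Assume also that, for $x\in Z$ and $r\in[s,4r_1]$, we have $E(x,r)\le\Lambda$ and $a$ is $h_0$-close on $B_r(x)$ to some matrix of $\Sb_\lambda$. Then $Z$ can be covered by $Ce^{CH}(r_1/s)^{N-3}$ balls of radius $s$.
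\end{corollary}

\begin{proof}
Let $r_0=s/\theta_0$. If $r_0>r_1$, a bounded number of balls suffices. Otherwise take a maximal $r_0$-separated subset $S$ of $Z$. By Lemma \ref{nondeg}, Proposition \ref{count} applies with $k=N-3$. Finally, each ball $B_{r_0}(x)$ with $x\in S$ is covered by $C$ balls of radius $s$.
\end{proof}

\section{The monotonicity inequality}

\noindent It remains to bound $E$ and $\int\RR\,dr/r$ uniformly. We first prove a monotonicity inequality with a small error. This suffices to show that the defects carry little energy, and from this we deduce an algebraic rate for the error. The rate in turn gives the bound on $E$, and the theorems follow.

\subsection{The inequality with a small error}

\noindent Fix a smooth function $\Phi$ with $\Phi(0)=1$, $\Phi'<0$ on $[0,1)$ and $\Phi=0$ on $[1,\infty)$. Given $b\in\Sb_\lambda$, set
$$\varphi_r(z):=\Phi\big(b^{-1}z\cdot z/r^2\big)\,,\qquad\Theta(x,r):=r^{2-N}\int\varphi_r(z-x)\,a[\nabla u]\,dz\,.$$
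With $c_0:=\sqrt\lambda/4$ we have
\begin{equation}\label{equiv}
c\,E(x,c_0r)\le\Theta(x,r)\le E(x,r)\,.
\end{equation}

For $w\in H^1(B_2;\Rb^d)$ and $r\in[1/2,1]$, let $\Psi_{r,t}(z):=z+t\varphi_r(z)z$, and put
$$\Theta_w(r):=r^{2-N}\int\varphi_r\,b[\nabla w]\,,\qquad V_w(r):=\frac d{dt}\Big|_{t=0}\int_{B_2}b[\nabla(w\circ\Psi_{r,t})]\,.$$
With $X=\varphi_r(z)z$ we have $V_w(r)=\int\big(2b_{ij}\,\partial_iw\cdot\partial_lw\,\partial_jX_l-b[\nabla w]\dive X\big)$. Computing $\nabla X$ leads to the usual identity
$$r\,\Theta_w'(r)=r^{2-N}V_w(r)-4r^{-N}\int\Phi'\big(b^{-1}z\cdot z/r^2\big)\,|z\cdot\nabla w|^2\,dz\,.$$
Hence
$$\Theta_w(1)-\Theta_w(1/2)\ge c\int_{B_{c_0}}|z\cdot\nabla w|^2-C\sup_{[1/2,1]}|V_w|\,.$$
Moreover $\|z\cdot\nabla(u-w)\|_{H^{-1}(B_{c_0})}\le C\|u-w\|_{L^2(B_1)}$, by an integration by parts. Consequently there is $c_1=c_1(N,\lambda)>0$ such that the \emph{deficit}
$$\DD(x,r):=\Theta(x,r/2)-\Theta(x,r)+c_1\RR(x,c_0r)$$
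satisfies, for every $w$,
\begin{equation}\label{deficit}
\DD(0,1)\le C\sup_{[1/2,1]}|V_w|+C\|u-w\|_{L^2(B_1)}^2+\sum_{r\in\{1/2,1\}}|\Theta(0,r)-\Theta_w(r)|\,.
\end{equation}
We always have $\DD(x,r)\le CE(x,r)$. Integrating the definition of $\DD$, we also get for $0<s<t$
\begin{equation}\label{sum}
c_1\int_{c_0s}^{c_0t}\RR(x,r)\,\frac{dr}r\le\sup_{t/2\le r\le t}E(x,r)+\int_s^t\DD(x,r)\,\frac{dr}r\,.
\end{equation}
In what follows, $\Theta$ and $\DD$ are formed with the matrix $b$ to which $a$ is assumed to be close.

\begin{lemma}\label{soft}
Given $\Lambda$ and $\tau>0$, there is $h_1>0$ with the following property. If $u$ is $a$-minimizing in $B_{4r}(x)$, $E(x,4r)\le\Lambda$, and $a$ is $h_1$-close to $b$ on $B_{4r}(x)$, then $\DD(x,r)\le\tau$.
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$, and consider counterexamples with $h_1\to0$. Along a subsequence $b_n\to b$, and Proposition \ref{compact} provides a $b$-minimizing limit $v$. Apply \eqref{deficit} with $w=v$ and the matrix $b_n$. Since $V_v=0$ for the matrix $b$, the right hand side tends to zero, a contradiction.
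\end{proof}

\subsection{The inequality with an algebraic error}

\begin{proposition}\label{rate}
There is $\alpha=\alpha(N,\M,\lambda)>0$ with the following property. Let $\rho\in(0,1]$, let $u$ be $a$-minimizing in $B_{8r}(x)$, and let $a$ be $\rho$-close to $b$ on this ball. If
$$E(y,s)\le\Lambda\qquad\text{for all }y\in B_{4r}(x)\text{ and }s\in[\rho r,4r]\,,$$
then $\DD(x,r)\le C\rho^\alpha$.
\end{proposition}

\begin{proof}
Take $x=0$ and $r=1$. Since $\DD(0,1)\le C\Lambda$, we may assume that $\rho$ is small in terms of $\Lambda$. Set $\delta:=\rho^{\kappa/(4N+7)}$ and $s:=\delta^2$, so that $\rho\le\rho^\kappa=\delta^{4N+7}$.
\vskip5pt

{\bf Step 1.} We show that the defects carry little energy. Let $Z=\{y\in B_3:E(y,\delta)>\delta_0\}$. On every ball in $B_8$ of radius at least $\delta$, the coefficient $a$ is $C\delta$-close to $b$. Fix $\tau>0$. If $\rho$ is small enough, Lemma \ref{soft} gives $\DD(y,t)\le\tau$ for $y\in B_3$ and $\delta\le t\le1$. By \eqref{sum},
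$$c_1\int_\delta^{c_0}\RR(y,t)\,\frac{dt}t\le\Lambda+\tau\log(1/\delta)\,.$$
Cover $B_3$ by $C$ balls of radius $r_1=c_0/6$, and apply Corollary \ref{cover} in each of them. Then $Z$ is covered by $C\delta^{3-N-C\tau}$ balls of radius $\delta$, where $C$ does not depend on $\tau$. We fix $\tau$ so that $C\tau\le1/2$. The concentric balls of radius $5\delta$ carry an energy at most $C\delta^{N-2}$ each. Thus the energy of $u$ in the $4\delta$-neighborhood of $Z$ is at most $C\delta^{1/2}$.

By Fubini's theorem there is $R\in(2,5/2)$ such that the energy in the $4\delta$-neighborhood of $\partial B_R$ is at most $C\delta$. Denote by $T_t$ the open $t$-neighborhood of $Z\cup\partial B_R$. Then
\begin{equation}\label{thin}
\int_{T_{4\delta}}|\nabla u|^2\le C\delta^{1/2}\,.
\end{equation}
\vskip5pt

{\bf Step 2.} We remove the oscillations. Choose $\zeta\in C_c^\infty(B_R;[0,1])$ with $\zeta=0$ on $T_\delta$, $\zeta=1$ on $B_R\setminus T_{2\delta}$, and $|\nabla^j\zeta|\le C\delta^{-j}$ for $j\le2$. The support of $\zeta$ does not meet $Z$, so \eqref{decay} gives $|u^s-u|\le C\delta^\beta$ there. We may therefore define
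$$w:=\Pi\big(u+\zeta(u^s-u)\big)\in H^1(B_R;\M)\,,\qquad P:=\zeta\,\nabla(\Pi\circ u^s)\in C_c^\infty(B_R;\Rb^{d\times N})\,.$$
We have $w=u$ near $\partial B_R$, and $\|w-u\|_{L^2(B_R)}\le C\|u^s-u\|_{L^2(B_R)}\le Cs$. Since $u$ is bounded, $\|P\|_{C^2}\le Cs^{-3}=C\delta^{-6}$. On $B_R\setminus T_{2\delta}$ we have $\nabla w=P$ almost everywhere. On $B_R\cap T_{2\delta}$,
$$|\nabla w|+|P|\le C\big(|\nabla u|+|\nabla u^s|+\delta^{-1}|u^s-u|\big)\,.$$
By \eqref{thin} it follows that
\begin{equation}\label{wP}
\int_{B_R\cap T_{2\delta}}|\nabla w|^2+\int_{B_R}|\nabla w-P|^2\le C\delta^{1/2}\,.
\end{equation}

On $B_R\setminus T_{2\delta}$, inequality \eqref{proj} and Lemma \ref{comp}(ii) give
$$b[\nabla w]\le(1+C\delta^\beta)\big(\omega_s*a[\nabla u]+C\rho s^{-2N-2}\big)\,,$$
and $\rho s^{-2N-2}\le\delta$. The $s$-neighborhood of this set is contained in $B_R$. Hence, for every $\varphi:\Rb^N\to[0,1]$ with Lipschitz constant at most $C$,
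\begin{equation}\label{lower}
\int_{B_R}\varphi\,b[\nabla w]\le\int_{B_R}\varphi\,a[\nabla u]+C\delta^\beta\,.
\end{equation}
\vskip5pt

{\bf Step 3.} We deform $w$ and restore the oscillations. For $r'\in[1/2,1]$ and $|t|\le c$, the map $\Psi=\Psi_{r',t}$ is a diffeomorphism equal to the identity outside $B_1$. Apply Lemma \ref{comp}(iii) in $B_R$ to the map $w\circ\Psi$ and the field $(P\circ\Psi)\nabla\Psi$. Here $q\le C\rho^\kappa\delta^{-6}\le C\delta$. The resulting map is a competitor for $u$. By \eqref{wP} and $\beta\le1/4$,
\begin{equation}\label{upper}
\int_{B_R}a[\nabla u]\le\int_{B_R}b[\nabla(w\circ\Psi_{r',t})]+C\delta^\beta\,.
\end{equation}

Subtract \eqref{lower}, written for $1-\varphi$, from \eqref{upper} with $t=0$. This gives the converse of \eqref{lower}, with an error $C\delta^\beta$. In particular $|\Theta(0,r')-\Theta_w(r')|\le C\delta^\beta$ for $r'\in\{1/2,1\}$.

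Next we combine \eqref{upper} with \eqref{lower} for $\varphi=1$. After a change of variables, the integral on the right of \eqref{upper} is a smooth function of $t$ whose second derivative is bounded by $C\int_{B_R}|\nabla w|^2\le C$. Therefore
$$0\le t\,V_w(r')+Ct^2+C\delta^\beta\qquad\text{for }|t|\le c\,.$$
The choice $t=\pm\delta^{\beta/2}$ yields $|V_w(r')|\le C\delta^{\beta/2}$. By \eqref{deficit}, $\DD(0,1)\le C\delta^{\beta/2}$, which is the claim.
\end{proof}

\subsection{The energy bound}

\noindent Proposition \ref{rate} assumes a bound on $E$ at small scales, which is itself a consequence of monotonicity. We break this circle by looking at the largest scale at which the bound fails.

\begin{proposition}\label{morrey}
Under the assumptions of Theorem \ref{thm2}, we have $E(x,r)\le C$ for all $x\in B_{3/2}$ and $r\in[\e,1/4]$.
\end{proposition}

\begin{proof}
Take $b=\bar a$, $r_*=1/100$ and $\Lambda_1=(2/r_*)^{N-2}\Lambda$. For $x\in\overline B_{7/4}$ and $r\in[r_*/2,r_*]$ we have $\Theta(x,r)\le\Lambda_1$. Define
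$$\varrho(x):=\sup\{r\in(0,r_*]:\ \Theta(x,r)\ge\Lambda_1+1\}\,,$$
with $\sup\emptyset=0$. Since $\Theta$ is continuous, $\varrho$ is upper semicontinuous on $\overline B_{7/4}$. By \eqref{equiv} there is $\Lambda_2=C(\Lambda_1+1)$ such that
\begin{equation}\label{above}
E(x,r)\le\Lambda_2\qquad\text{for }x\in\overline B_{7/4}\text{ and all positive }r\in[\varrho(x),1/4]\,.
\end{equation}
It is enough to find $K=K(N,\M,\lambda,L,\gamma,\Lambda)$ such that $\varrho\le K\e$ on $B_{3/2}$. Indeed, the radii between $\e$ and $K\e$ then only cost a constant factor.

Let $\tau\in(0,1/6)$, to be fixed below. By Lemma \ref{soft} and $(H_3)$, there is $K\ge1$ such that $\DD(x,r)\le\tau$ whenever $\max\{\varrho(x),K\e\}\le r\le r_*$. Suppose that $\varrho(x_0)>K\e$ for some $x_0\in B_{3/2}$. Let $x$ maximize $y\mapsto\sqrt{\varrho(y)}-|y-x_0|$ over $\overline B_{7/4}$. Then $\varrho(x)>K\e$, $|x-x_0|\le\sqrt{\varrho(x)}$, and
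\begin{equation}\label{pick}
\varrho(y)\le2\varrho(x)+2|y-x|^2\qquad\text{for }y\in\overline B_{7/4}\,.
\end{equation}
Put $t_j=2^j\varrho(x)$, and let $J$ be such that $t_J\in(r_*/2,r_*]$. We have $\Theta(x,t_0)\ge\Lambda_1+1$ and $\Theta(x,t_J)\le\Lambda_1$, so
\begin{equation}\label{one}
1\le\sum_{j=1}^J\DD(x,t_j)\,.
\end{equation}
Each term is at most $\tau$. Thus $J\ge1/\tau>6$, and $|x-x_0|\le2^{-J/2}<1/8$. In particular $B_{4t_j}(x)\subset B_{7/4}$ and $B_{8t_j}(x)\subset B_2$.

By \eqref{pick}, $\varrho\le(2^{1-j}+2^{j-J})\,t_j$ on $B_{4t_j}(x)$. By $(H_3)$, $a$ is $L2^{-\gamma j}$-close to $\bar a$ on $B_{8t_j}(x)$. In view of \eqref{above}, Proposition \ref{rate} applies at the radius $t_j$ with $\rho_j=2L2^{-\gamma j}+2^{j-J}$, provided that $\rho_j\le1$. In all cases we obtain
$$\DD(x,t_j)\le\min\{\tau,C\rho_j^\alpha\}\le C\tau^{1/2}\rho_j^{\alpha/2}\,,$$
where $C$ depends neither on $\tau$ nor on $J$. Now \eqref{one} gives $1\le C\tau^{1/2}$, which is false if $\tau$ has been chosen small enough.
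\end{proof}

\subsection{Proof of Theorem \ref{thm1} and Theorem \ref{thm2} completed}

\noindent The scales above and below $\e$ are both covered by the next statement. It allows $\e=0$, in which case all radii are understood to be positive.

\begin{proposition}\label{final}
Let $\e\in[0,1/4]$, and let $u$ be $a$-minimizing in $B_2$. Assume that for each $x\in B_{3/2}$ there is $b_x\in\Sb_\lambda$ such that, for all $r\in[\e,1/4]$, we have $E(x,r)\le\Lambda$ and $a$ is $L\big((\e/r)^\gamma+r^\gamma\big)$-close to $b_x$ on $B_r(x)$. Then there are constants $K\ge1$ and $r_1\in(0,1/8)$ such that, for $s\in[K\e,r_1]$, the set
$$Z_s:=\{x\in B_1:\ E(x,s)>\delta_0\}$$
can be covered by $Cs^{3-N}$ balls of radius $s$. Moreover the conclusions of Theorem \ref{thm2} hold.
\end{proposition}

\begin{proof}
Let $x\in B_1$ and $r\in[\e,1/32]$. We use Proposition \ref{rate} with $b=b_x$ and $\rho=8L((\e/r)^\gamma+r^\gamma)$, or the bound $\DD\le CE$ if $\rho>1$. In both cases
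$$\DD(x,r)\le C\big((\e/r)^\gamma+r^\gamma\big)^\alpha\,.$$
Hence \eqref{sum} gives $\int_\e^{c_0/32}\RR(x,r)\,dr/r\le C$, provided that $\e<c_0/32$. Choose $K$ large and $r_1\le c_0/192$ small, so that $L((\e/r)^\gamma+r^\gamma)\le h_0$ for $r\in[K\e,4r_1]$. The covering of $Z_s$ follows from Corollary \ref{cover}, applied in a bounded number of balls of radius $r_1$.

If $x\in B_1\setminus Z_s$, then $u$ is continuous near $x$ by the proof of Lemma \ref{holder}. Thus $B_1\cap\sing u\subset Z_s$. At such a point $x$ we also have $G_\e u(x)\le C/s$. Indeed, Proposition \ref{lip} controls the averages over radii $t\le s$, and the bound on $E$ controls those over radii $t\geq s$. Therefore
$$\LL^N\big(\{x\in B_1:\ G_\e u(x)>C/s\}\big)\le\LL^N(Z_s)\le Cs^3\qquad\text{for }s\in[K\e,r_1]\,.$$
Radii larger than $r_1$, and radii between $c\e$ and $K\e$, are handled by changing the constants. Finally $G_\e u\le C/\e$ in $B_1$, so the level set in Theorem \ref{thm2} is empty for $r<c\e$.
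\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By $(H_3)$ and Proposition \ref{morrey}, we may apply Proposition \ref{final} with $b_x=\bar a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step 1.} We first treat a coefficient $a$ on $B_2$ with $C^{0,\gamma}$ seminorm at most $L$, not necessarily periodic, and an $a$-minimizing map $u$ with energy at most $\Lambda$. Fix $x\in B_{3/2}$, and change variables linearly so that $a(x)=I$. Let $e(r)=\int_{B_r(x)}|\nabla u|^2$. Comparison with the homogeneous extension of $u|_{\partial B_r(x)}$ gives, as in \cite{SU},
$$e(r)\le(1+Cr^\gamma)\,\frac{r}{N-2}\,e'(r)\qquad\text{for a.e. }r\le c\,.$$
Hence $e^{Cr^\gamma}r^{2-N}e(r)$ is nondecreasing. It follows that $E(x,r)\le C$ for all $r\le1/4$. By Lemma \ref{examples}(ii), Proposition \ref{final} applies with $\e=0$ and $b_x=a(x)$. Since $|\nabla u|\le G_0u$ almost everywhere, $u$ satisfies the conclusions of Theorem \ref{thm1}.
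\vskip5pt

{\bf Step 2.} Now consider $u=u_\e$. For $\e\leq1/4$, Lemma \ref{examples}(i) shows that $a(\cdot/\e)$ satisfies $(H_3)$, so Propositions \ref{morrey} and \ref{final} apply. If $\e>r_1/K$, the theorem follows from Step 1. Assume therefore that $K\e\le r_1$.

Let $x\in B_1\setminus Z_{K\e}$. By Lemma \ref{examples}(ii), $a(\cdot/\e)$ is $C(s/\e)^\gamma$-close to $a(x/\e)$ on $B_s(x)$. We apply Proposition \ref{lip} in $B_{K\e}(x)$, with microscale zero. It gives $|\nabla u(x)|\le CG_\e u(x)$ for almost every such $x$. Thus the part of $\{|\nabla u|>1/r\}$ lying in $B_1\setminus Z_{K\e}$ has measure at most $Cr^3$.

The set $Z_{K\e}$ contains $B_1\cap\sing u$, and it is covered by $C\e^{3-N}$ balls $B_\e(y)$ with $y\in B_{3/2}$. For each of them, the map $u(y+\e\,\cdot)$ has energy at most $C$ in $B_2$, by Proposition \ref{morrey}. Its coefficient has $C^{0,\gamma}$ seminorm at most $L$. By Step 1, for $r\le\e$ we get
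$$\LL^N\big(\{|\nabla u|>1/r\}\cap B_\e(y)\big)\le C\e^N(r/\e)^3\,,$$
and $B_\e(y)\cap\sing u$ is covered by $C(r/\e)^{3-N}$ balls of radius $r$. Summing over the balls gives both conclusions for $r\le\e$. For $r\ge\e$ they follow from $\LL^N(Z_{K\e})\le C\e^3$ and Theorem \ref{thm2}. Letting $r\to0$ in the covering estimate bounds $\HH^{N-3}(B_1\cap\sing u)$.
\end{proof}

\begin{corollary}\label{strong}
In the setting of Theorem \ref{thm1}, suppose that $u_\e\rightharpoonup u$ in $H^1(B_2)$ along a sequence $\e\to0$. Then for every $q<3$,
$$\nabla u_\e-\partial_iu\otimes\big(e_i+\nabla\chi_i^\#(\cdot/\e)\big)\to0\qquad\text{in }L^q(B_1)\,.$$
\end{corollary}

\begin{proof}
Let $\psi_i=z_i+\e\chi_i^\#(z/\e)$, let $P$ be a smooth matrix field, and let $0\le g\in C_c^\infty(B_2)$. We use Proposition \ref{compact}, \eqref{dc1} and \eqref{dc2} on small balls, together with a partition of unity. They give
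$$\int g\,a(\cdot/\e)[\nabla u_\e-P_i\otimes\nabla\psi_i]\to\int g\,a_{\rm hom}[\nabla u-P]\,.$$
By Schauder's estimate, $\nabla\chi_i^\#$ is bounded. Letting $P\to\nabla u$ in $L^2$, we obtain the convergence in $L^2(B_1)$. By Theorem \ref{thm1}, the sequence is bounded in $L^q(B_1)$ for every $q<3$, and we conclude by interpolation.
\end{proof}

\begin{remark}
Let $3\le\ell\le N$, and suppose that minimizing harmonic maps from domains of $\Rb^N$ into $\M$ have $\HH^{N-\ell+1}$-negligible singular sets. Then Lemma \ref{nondeg} holds with $N-\ell+1$ vectors, and Proposition \ref{count} can be used with $k=N-\ell$. Both theorems then hold with $3$ replaced by $\ell$.
\end{remark}

\end{document}
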